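\documentclass[a4paper,11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\newcommand{\R}{\mathbb R}
\newcommand{\F}{\mathbb F}
\newcommand{\eps}{\varepsilon}
\newcommand{\one}{\mathbf 1}

\title{Smooth realization: a profinite counterexample}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We show that the smooth realization problem has a negative answer for actions of free groups with discrete spectrum, even if the model is only required to have the same orbits.
We construct a free ergodic profinite action of the free group $\F_2$ that is not orbit equivalent to any action of a countable group by $C^1$ diffeomorphisms of a manifold.
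The dimension and the invariant measure are arbitrary, and the manifold need not be compact.
More precisely, every Borel homomorphism from our action to an equivalence relation generated by bi-Lipschitz maps in finite dimension sends almost all points into one class.
The Lipschitz assumption cannot be replaced by H\"older continuity of every exponent less than~$1$.
As a consequence, there is a solenoid over the surface of genus two that embeds in no $C^1$ foliation.
The obstruction is combinatorial.
By the Marcus--Tardos theorem, a smooth action has balanced partitions of every size whose quotient graphs have bounded degree, and we prove that a fast-growing tower of random lifts does not.
\end{abstract}

\section{Introduction}\label{sec:intro}

Ergodic theory started with differential equations and soon moved to abstract measure spaces.
One may wonder how much generality was gained on the way.
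The \emph{smooth realization problem}, usually traced to von Neumann~\cite{vN32}, asks which measure-preserving systems can be modeled by diffeomorphisms of a manifold.
The answer depends on which group acts, on which invariant measures are allowed, and on how faithful the model has to be.

For a single ergodic transformation and compact manifolds, finite entropy is necessary~\cite{Kush65}.
Lind and Thouvenot~\cite{LT78} showed that it is also sufficient if the invariant measure may be singular.
If the measure has to be a positive smooth volume, a recent preprint gives a system of zero entropy with no $C^\infty$ model~\cite{OAI26}.
For commuting transformations, Katok and Thouvenot~\cite{KT97} found obstructions in the growth of the number of orbit names.
All these obstructions disappear if the model only has to reproduce the partition into orbits.
Indeed every free ergodic action of an infinite amenable group is orbit equivalent to an irrational rotation~\cite{Dye59,OW80}.

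We consider the problem for the simplest actions of the simplest non-amenable groups.
An action is \emph{profinite} if it is an inverse limit of actions on finite sets.
Such an action has discrete spectrum and preserves a metric.
We will see that a profinite action of a free group can nevertheless fail to have a smooth model, under the most generous reading of these words.

\subsection{Smooth models in the weakest sense}

A countable Borel equivalence relation is \emph{Lipschitz} if, up to Borel isomorphism, it lives on a Borel subset $M$ of some $\R^n$ and is a countable union of graphs of bi-Lipschitz maps between Borel subsets of $M$.
No uniform bound on the Lipschitz constants is required.
Given an action of a countable group $\Gamma$ on a probability space $(X,\mu)$, a \emph{homomorphism} to a relation $E$ on $M$ is a Borel map $\varphi\colon X\to M$ such that $(\varphi(x),\varphi(\gamma x))\in E$ for every $\gamma\in\Gamma$ and almost every~$x$.
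It is \emph{trivial} if it maps a conull set into a single class of $E$.
Isomorphisms, factor maps, orbit equivalences and Borel reductions are all homomorphisms.
Our main result is the following.

\begin{theorem}\label{thm:main}
The free group $\F_2$ has an essentially free, ergodic, profinite action all of whose homomorphisms to Lipschitz relations are trivial.
\end{theorem}

\begin{corollary}\label{cor:main}
Let $\F_2\curvearrowright (X,\mu)$ be the action of Theorem~\ref{thm:main}.
\begin{enumerate}
\item It is not orbit equivalent, even after restriction to a set of positive measure, to an action of a countable group by $C^1$ diffeomorphisms of a manifold with an invariant Borel probability measure.
\item The factor $L^\infty(X)\rtimes\F_2$ is not isomorphic to the group measure space factor of any essentially free ergodic action of that kind.
\item Its suspension over the closed surface of genus two is a solenoid with no embedding into a $C^1$-foliated manifold that maps each leaf onto a leaf.
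\end{enumerate}
\end{corollary}

Here a \emph{solenoid} is an inverse limit of finite covers of a closed manifold.
Clark and Hurder~\cite{CH11} and Hurder~\cite{Hur17} study the question of which solenoids, and more generally which laminations with Cantor transversals, occur as minimal sets of smooth foliations.
The third item shows that not every solenoid does, whatever the codimension and the transverse metric.
We know of no earlier profinite action of a free group without a smooth model, even for isomorphism in place of orbit equivalence.
Our results say nothing about actions of $\mathbb Z$.

\subsection{How general are Lipschitz relations?}

The following relations are Lipschitz.
\begin{itemize}
\item The orbit relation of a countable group of $C^1$ diffeomorphisms, or of locally bi-Lipschitz homeomorphisms, of a second countable $C^1$ manifold. To see it, cut the manifold into countably many Borel pieces lying in charts, and place them in disjoint boxes of $\R^n$.
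\item The relation induced by a $C^1$ foliation on a complete transversal, for the same reason.
\item The orbit relation of a countable group of bi-Lipschitz homeomorphisms of a complete doubling metric space. Indeed, after taking the square root of the metric, such a space has a bi-Lipschitz embedding in some $\R^n$~\cite{Ass83}.
\end{itemize}
The last item covers every tower of finite actions in which the successive covering degrees are bounded.
Thus the degrees in our example have to be unbounded.
In Section~\ref{sec:consequences} we check that Theorem~\ref{thm:main} fails if either the finite dimension or the Lipschitz condition is relaxed.

\subsection{Why do the usual obstructions not apply?}

Entropy cannot detect our example.
In a profinite action, a partition coming from a finite level has only finitely many translates, so the number of orbit names is bounded.
Moreover, for a non-amenable group, every free action orbit equivalent to a profinite one has zero entropy; see~\cite[Section~4.6]{Bow17}.
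For groups with property~(T), cocycle superrigidity reduces many questions on orbit equivalence to questions on isomorphism~\cite{Ioa11}, but free groups have no such rigidity.

The closest results go in the opposite direction, with profinite actions as the \emph{target}.
Hjorth~\cite{Hjo05} showed that the Bernoulli shift of $\F_2$ is not Borel reducible to a profinite action, and Ioana~\cite{Ioa19} proved the same for certain translation actions on compact connected groups.
Together with Ioana's theorem, Theorem~\ref{thm:main} shows that neither of the two families, smooth actions and profinite actions, accounts for the other.

\subsection{Partitions with bounded degree}

Cut $X$ into $m$ parts of equal measure, and link two parts when a generator sends a point of one into the other.
We call an action \emph{collapsible} if, after discarding a small set, this graph can be given a degree bounded independently of $m$, for \emph{every} $m$.
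This is a measured analogue of the partition sequences of bounded red degree that define twin-width~\cite{BKTW22}, which generalize a decomposition of permutations due to Guillemot and Marx~\cite{GM14}.
We use two ingredients from that theory: partitions of bounded degree exclude large grids, and the Marcus--Tardos theorem~\cite{MT04} turns the absence of grids into a linear bound.
They imply that an ergodic action with a non-trivial homomorphism to a Lipschitz relation is collapsible.

Random graphs of bounded degree have unbounded twin-width, by counting~\cite{BGKTW22}, and this was used to build groups of infinite twin-width~\cite{BGTT22}.
It is thus natural to try a tower of random lifts.
However, a partition of the limit need not come from one level of the tower.
It can depend a little on each of many levels, and it then looks, from any one of them, like a \emph{fractional} partition, to which the counting argument does not apply.
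Most of our work goes into this point.

\paragraph*{Roadmap for the proof of Theorem~\ref{thm:main}.}
Fix a partition of bounded degree with many parts.
We reveal a random point $x$ level by level, and follow the amount $r_k(x)$ of information still missing, after $k$ levels, to know the part of $x$.
This quantity starts high and tends to $0$.

We first show that it cannot descend gradually.
Each level that carries some information yields a vector in the new spectrum of that level.
These vectors are almost equivariant, because the partition has bounded degree.
The strong convergence theorem of Bordenave and Collins~\cite{BC19} then bounds their total square norm.
Hence $r_k(x)$ takes its values in a bounded number of unit intervals, and there is a very long window that most points jump over in a single step.

We then show that such a jump is impossible.
Just after the jump, the part of $x$ belongs to a short list attached to a vertex of the current level, and each part appears in very few lists.
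Since the lists of adjacent vertices are correlated, this contradicts an entropy inequality for random lifts.
The inequality is the edge--vertex inequality of~\cite{Bol81,Bow10,BS18}.
Splitting information along a filtration is also the method of Cs\'oka, Harangi and Vir\'ag~\cite{CHV20} for factors of independent labels, and controlling likelihood ratios by sums of Hellinger distances goes back to Kakutani~\cite{Kak48}.

\subsection{Organization of the paper}

Section~\ref{sec:prelim} fixes the notation and states the results that we import.
Section~\ref{sec:collapsible} defines collapsible actions and obtains them from Lipschitz relations.
In Section~\ref{sec:lifts} we establish two properties of random lifts and build the tower.
In Section~\ref{sec:tower} we prove that the tower is not collapsible.
Section~\ref{sec:consequences} derives Theorem~\ref{thm:main} and Corollary~\ref{cor:main}, and Section~\ref{sec:conclusion} lists some questions.

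\section{Preliminaries}\label{sec:prelim}

We write $[m]=\{1,\dots,m\}$. Logarithms are natural, and manifolds are second countable.

\subsection{Lifts and towers}

Until Section~\ref{sec:consequences}, $\Gamma$ is the free group on a set $S$ of \emph{three} generators.
The six elements of $S^\pm=S\cup S^{-1}$ are called \emph{directions}.

Let $U$ be a finite $\Gamma$-set.
An \emph{$N$-lift} of $U$ is the $\Gamma$-set $U\times[N]$ defined by
\[
s(u,v)=(su,\pi_{s,u}(v)),
\]
where $\pi_{s,u}$ is a permutation of $[N]$ for each $s\in S$ and $u\in U$.
In a \emph{random} $N$-lift these permutations are independent and uniform.
We say that an event holds \emph{with high probability} if its probability tends to $1$ as $N\to\infty$, all other parameters being fixed.

We give $[N]$ the uniform probability measure, and denote by $\mathcal H_N\subset L^2([N])$ the space of real functions of mean zero.
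A permutation $\pi$ acts on these spaces by $\pi f=f\circ\pi^{-1}$.

A \emph{tower} is a sequence $X_0,X_1,\dots$ where $X_0$ is a point and $X_k$ is an $N_k$-lift of $X_{k-1}$.
Its \emph{limit} is $X=\prod_{k\geq1}[N_k]$, with the product $\mu$ of the uniform measures and the induced action of $\Gamma$.
For $x\in X$ we write $x_k$ for its $k$-th coordinate, $x_{\leq k}$ for its image in $X_k$, and $x_{<k}=x_{\leq k-1}$.
The permutations defining $X_k$ are denoted by $\pi_{s,u}$ with $u\in X_{k-1}$.

\subsection{Entropy}

We use $H$ for Shannon entropy, $I$ for mutual information, and $h$ for the binary entropy function.
Shearer's inequality~\cite{CGFS86} says that if $Z_1,\dots,Z_\ell$ are finite random variables and every index belongs to at least three of the sets $J_1,\dots,J_q\subseteq[\ell]$, then
\[
\sum_{j} H\big((Z_i)_{i\in J_j}\big)\geq 3H(Z_1,\dots,Z_\ell).
\]
For two probability densities $f,g$, Jensen's inequality gives
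\begin{equation}\label{eq:hell}
\int(\sqrt f-\sqrt g)^2=2-2\int\sqrt{fg}\leq-2\log\int\sqrt{fg}\leq\int f\log\frac fg .
\end{equation}

\subsection{Grids and strong convergence}

Let $M$ be a totally ordered set.
A \emph{$t$-grid} in $G\subseteq M\times M$ is a family of points $(p_{ij},q_{ij})\in G$, for $i,j\in[t]$, such that $p_{ij}<p_{i'j'}$ whenever $i<i'$, and $q_{ij}<q_{i'j'}$ whenever $j<j'$.
We use the Marcus--Tardos theorem in the following form.

\begin{theorem}[\cite{MT04}]\label{thm:MT}
For every $t$ there is a constant $c_t$ such that, for every $m$, a subset of $[m]\times[m]$ with no $t$-grid has at most $c_tm$ elements.
\end{theorem}

In the next statement, $\lambda$ is the left regular representation of the free group on $g_1,\dots,g_q$.

\begin{theorem}[\cite{BC19}]\label{thm:BC}
Let $a_1,\dots,a_q$ be square matrices of the same size, and let $\pi_1,\dots,\pi_q$ be independent uniform permutations of $[N]$, acting on $\mathcal H_N$.
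As $N\to\infty$,
\[
\Big\|\sum_i a_i\otimes\pi_i+a_i^*\otimes\pi_i^{-1}\Big\|\longrightarrow\Big\|\sum_i a_i\otimes\lambda(g_i)+a_i^*\otimes\lambda(g_i)^{-1}\Big\|\qquad\text{in probability.}
\]
\end{theorem}

\section{Lipschitz relations and collapsible actions}\label{sec:collapsible}

A set $W\subseteq[m]\times[m]$ has \emph{degree at most $d$} if each row and each column contains at most $d$ of its elements.
Let $\Gamma$ act on $(X,\mu)$ preserving the measure.
An \emph{$(m,d,\eps)$-partition} is a measurable map $Y\colon X\to[m]$, whose fibers, called \emph{parts}, have measure $1/m$, with the following property.
For each $s\in S$ there are a set $W_s\subseteq[m]\times[m]$ of degree at most $d$ and a set $D_s\subseteq X$ of measure at least $1-\eps$ such that
\[
(Y(x),Y(sx))\in W_s\qquad\text{for all }x\in D_s.
\]
The action is \emph{collapsible} if for every $\eps>0$ there is a $d$ such that it has an $(m,d,\eps)$-partition for every $m$.

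For instance, an action by rotations of the circle is collapsible, as equal arcs form an $(m,2,0)$-partition.
The limit of any tower has an $(m,1,0)$-partition whenever $m=|X_k|$.
So the content of the definition lies in the sizes $m$ that fall between two levels.

We order $[0,1)^n$ by interleaving the binary digits of the coordinates, using the expansions that do not end with ones only.
This gives a Borel injection into $[0,1)$, under which every half-open dyadic cube is an interval of the order.
The next proof adapts the argument of~\cite{BKTW22} that a matrix ordered along a contraction sequence has no large mixed minor.

\begin{lemma}\label{lem:grid}
Let $G$ be the graph of an $L$-bi-Lipschitz map between subsets of $[0,1)^n$.
If $G$ has a $t$-grid, then $t\leq2(2L\sqrt n+2)^n$.
\end{lemma}

\begin{proof}
Assume $t\geq2$, and set $P_i=\{p_{ij}:j\in[t]\}$ and $Q_j=\{q_{ij}:i\in[t]\}$.
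Each of these sets has $t$ points, since $G$ is the graph of an injective map.
Let $a\geq0$ be the largest integer such that one of them lies in a dyadic cube of side $2^{-a}$.
By symmetry, say that it is $P_i$.

The set $\{q_{i1},\dots,q_{it}\}$ has diameter at most $L\sqrt n\,2^{-a}$, so it meets at most $(2L\sqrt n+2)^n$ dyadic cubes of side $2^{-a-1}$.
If one of these cubes contained three of its points, it would contain $q_{ij}$ and $q_{ij'}$ with $j'\geq j+2$.
Being an interval, it would then contain all of $Q_{j+1}$, contrary to the choice of $a$.
\end{proof}

\begin{theorem}\label{thm:collapsible}
An ergodic action of $\Gamma$ with a non-trivial homomorphism to a Lipschitz relation is collapsible.
\end{theorem}

\begin{proof}
Let $\varphi\colon X\to M$ be a non-trivial homomorphism to a Lipschitz relation $E$.
We may assume that $M\subseteq(0,1)^n$.
Indeed a diffeomorphism from $\R^n$ to $(0,1)^n$ is bi-Lipschitz on bounded boxes, and the graphs covering $E$ can be cut accordingly.
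The measure $\varphi_*\mu$ has no atom, since otherwise the preimage of the class of that atom would be conull, by ergodicity.

Fix $\eps>0$.
Among the graphs covering $E$, choose $G_1,\dots,G_J$ such that, for each $s\in S$, the pair $(\varphi(x),\varphi(sx))$ lies in their union outside a set of measure $\eps/3$.
By Lemma~\ref{lem:grid}, there is a $t$ such that no $G_j$ has a $t$-grid.
Set $d=\lceil3Jc_t/\eps\rceil$.

Now let $m$ be arbitrary.
Divide $M$ into consecutive intervals $I_1,\dots,I_m$ of $\varphi_*\mu$-measure $1/m$, and let $Y(x)$ be the index of the interval containing $\varphi(x)$.
For each $j$, the set of pairs $(a,b)$ such that $I_a\times I_b$ meets $G_j$ has no $t$-grid.
By Theorem~\ref{thm:MT}, the union $W$ of these $J$ sets has at most $Jc_tm$ elements.
So at most $\eps m/3$ rows and at most $\eps m/3$ columns contain more than $d$ elements of $W$.
Deleting the elements in these rows and columns leaves a set of degree at most $d$, which contains $(Y(x),Y(sx))$ outside a set of measure $\eps$.
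\end{proof}

\section{Two properties of random lifts}\label{sec:lifts}

The first property deals with levels that carry little information on a partition, and the second with levels that carry a lot.

\subsection{A spectral gap with matrix coefficients}

A \emph{contraction} is here a linear map of norm at most $1$.
An $N$-lift of $U$ is \emph{$m$-spectral} if, for all contractions $K_{s,u}$ of $\R^m$ and all vectors $\zeta_u\in\R^m\otimes\mathcal H_N$,
\begin{equation}\label{eq:spectral}
\sum_{s\in S,\,u\in U}\big\langle(K_{s,u}\otimes\pi_{s,u})\zeta_u,\ \zeta_{su}\big\rangle\leq\frac52\sum_{u\in U}\|\zeta_u\|^2 .
\end{equation}

\begin{lemma}\label{lem:spectral}
With high probability, a random $N$-lift of $U$ is $m$-spectral.
\end{lemma}

\begin{proof}
Let $e_{u',u}$ be the matrix units of $\R^U$, and let $\Phi$ be the sum of $\sum_{s,u}e_{su,u}\otimes K_{s,u}\otimes\pi_{s,u}$ and of its adjoint.
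The left side of~\eqref{eq:spectral} is $\frac12\langle\Phi\zeta,\zeta\rangle$, so we need $\|\Phi\|\leq5$.

First fix the contractions.
By Theorem~\ref{thm:BC}, $\|\Phi\|$ converges in probability to the norm of an operator on $\ell^2(U\times F;\R^m)$, where $F$ is the free group on letters $g_{s,u}$.
Its non-zero blocks are contractions, placed on the edges $(u,g)\sim(su,g_{s,u}g)$.
These edges form a $6$-regular graph, which is a forest because a non-backtracking path spells a reduced word of $F$.
By the triangle inequality, the norm is at most that of the adjacency operator of this forest, that is $2\sqrt5<4.5$.

The tuples of contractions form a compact set, so we can choose a finite $\frac1{20}$-net of it for the maximum of the operator norms.
With high probability $\|\Phi\|\leq4.6$ on the whole net.
Moving every $K_{s,u}$ by at most $\frac1{20}$ moves $\Phi$ by at most $\frac6{20}$, which concludes.
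\end{proof}

Since the contractions are arbitrary, this property of one level applies to partitions that depend on all the levels.

\begin{lemma}\label{lem:poincare}
Let $X$ be the limit of a tower whose $k$-th lift is $m$-spectral, and let $Y\colon X\to[m]$ be measurable.
If $\zeta\colon X\to\mathcal H_{N_k}$ depends only on $x_{<k}$ and $Y(x)$, then
\[
\int\|\zeta\|^2\,d\mu\leq\sum_{s\in S}\int\big\|\zeta(sx)-\pi_{s,x_{<k}}\zeta(x)\big\|^2\,d\mu(x).
\]
\end{lemma}

\begin{proof}
For $u\in X_{k-1}$, let $L_u\subseteq L^2(X,\mu)$ be spanned by the indicator functions of the sets $\{x_{<k}=u,\ Y(x)=y\}$ with $y\in[m]$.
We identify $L_u$ isometrically with a subspace of $\R^m$.
Let $K_{s,u}$ send $f\in L_u$ to the orthogonal projection of $f\circ s^{-1}$ on $L_{su}$, and vanish on $L_u^\perp$.
It is a contraction.
The restriction of $\zeta$ to $\{x_{<k}=u\}$ is an element $\zeta_u$ of $L_u\otimes\mathcal H_{N_k}$, and~\eqref{eq:spectral} reads
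\[
\sum_{s\in S}\int\big\langle\pi_{s,x_{<k}}\zeta(x),\zeta(sx)\big\rangle\,d\mu\leq\frac52\int\|\zeta\|^2\,d\mu .
\]
Expanding the squares, the right side in the statement is at least $(6-5)\int\|\zeta\|^2\,d\mu$.
\end{proof}

\subsection{An entropy inequality, and short lists}

Let $z=(u,v)$ be a uniformly random point of an $N$-lift of $U$.
The lift is \emph{$(q,\eta)$-typical} if every coloring $c$ of it with at most $q$ colors satisfies
\begin{equation}\label{eq:typical}
\sum_{s\in S}I\big(c(z);c(sz)\mid u\big)\leq H\big(c(z)\mid u\big)+\eta .
\end{equation}
The following is the standard first moment computation of~\cite{Bol81,Bow10,BS18}, carried out over a base.

\begin{lemma}\label{lem:typical}
For every $q$ and $\eta>0$, a random $N$-lift of $U$ is $(q,\eta)$-typical with high probability.
\end{lemma}

\begin{proof}
For each $(s,u)$, prescribe the number of indices $v$ for which $(c(u,v),c(s(u,v)))$ takes each possible value.
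There are at most $(N+1)^{3|U|q^2}$ such prescriptions.
A prescription determines the entropy $H_u$ of the colors over $u$, and the mutual information $I_{s,u}$ of the pair of colors along $(s,u)$.
At most $\exp(N\sum_uH_u)$ colorings have the right number of points of each color over each $u$.

Fix one of them.
The probability that $\pi_{s,u}$ realizes the prescribed numbers is the multinomial coefficient of the joint distribution divided by those of its two marginals.
This is at most $(N+1)^{2q}\exp(-NI_{s,u})$, and these events are independent.
If the prescription violates~\eqref{eq:typical}, then $\sum_{s,u}I_{s,u}>\sum_uH_u+|U|\eta$.
So the probability that some coloring violates~\eqref{eq:typical} is at most a polynomial in $N$ times $e^{-N|U|\eta}$.
\end{proof}

We now pass from colors to lists of colors.
Given sets $W_s\subseteq[m]\times[m]$ for $s\in S$, we let $W_{s^{-1}}$ be the transpose of $W_s$.
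Given lists $\Lambda(z)\subseteq[m]$, an element $y\in\Lambda(z)$ is \emph{supported in direction $t$} if there is a $y'\in\Lambda(tz)$ with $(y,y')\in W_t$.

\begin{lemma}\label{lem:lists}
Consider a $(2^{6m},\eta)$-typical $N$-lift of $U$, and sets $W_s\subseteq[m]\times[m]$ of degree at most $d$.
Let each point $z$ of the lift have a list $\Lambda(z)\subseteq[m]$ of at most $\ell$ elements, where $\ell,d\geq1$.
Assume that
\begin{itemize}
\item for all $u\in U$ and $y\in[m]$, at most $e^{-22\ell d}N$ indices $v$ satisfy $y\in\Lambda(u,v)$, and
\item every element of every list is supported in at least three directions.
\end{itemize}
Then the proportion $\alpha$ of points with a non-empty list is at most $2\eta$.
\end{lemma}

\begin{proof}
Let $\Lambda_t(z)$ be the set of elements of $\Lambda(z)$ supported in direction $t$.
We color $z$ by $c(z)=(\Lambda_t(z))_{t\in S^\pm}$.
This uses at most $2^{6m}$ colors, and $c(z)$ determines $\Lambda(z)$.
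The directions $s$ and $s^{-1}$ give the same mutual information, so~\eqref{eq:typical} yields
\begin{equation}\label{eq:one}
\sum_{t\in S^\pm}I\big(c(z);c(tz)\mid u\big)\leq2H(c\mid u)+2\eta .
\end{equation}
The list $\Lambda_t(z)$ is a subset of a set of at most $d|\Lambda(tz)|$ elements that is determined by $\Lambda(tz)$.
Hence $H(\Lambda_t(z)\mid c(tz),u)\leq\ell d\alpha$, and
\begin{equation}\label{eq:two}
I\big(c(z);c(tz)\mid u\big)\geq H(\Lambda_t\mid u)-\ell d\alpha .
\end{equation}

We claim that
\begin{equation}\label{eq:three}
\sum_{t\in S^\pm}H(\Lambda_t\mid u)\geq3H(c\mid u)-15\ell\alpha .
\end{equation}
To prove it, fix $u$ and let $v$ be uniform.
Let $\alpha_u$ and $\alpha_{u,t}$ be the probabilities that $\Lambda$ and $\Lambda_t$, respectively, are non-empty.
Write $\Lambda$ as an increasing tuple.
Let its \emph{pattern} $\rho$ record its length and, for each position, the directions in which the entry is supported.
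There are at most $65^\ell\leq e^{5\ell}$ non-empty patterns, so
\[
H(c)=H(\rho)+H(\Lambda\mid\rho)\leq h(\alpha_u)+5\ell\alpha_u+H(\Lambda\mid\rho).
\]
Given $\rho$, each $\Lambda_t$ is the subtuple on a fixed set of positions, and every position is covered at least three times.
Shearer's inequality gives $\sum_tH(\Lambda_t\mid\rho)\geq3H(\Lambda\mid\rho)$.
As $\rho$ determines whether $\Lambda_t$ is empty, we also have $H(\Lambda_t)\geq h(\alpha_{u,t})+H(\Lambda_t\mid\rho)$.
Finally $\alpha_{u,t}\leq\alpha_u$ and $\sum_t\alpha_{u,t}\geq3\alpha_u$, so the concavity of $h$ gives $\sum_th(\alpha_{u,t})\geq3h(\alpha_u)$.
Altogether $\sum_tH(\Lambda_t)\geq3H(c)-15\ell\alpha_u$, and averaging over $u$ proves~\eqref{eq:three}.

Inequalities~\eqref{eq:one}, \eqref{eq:two} and~\eqref{eq:three} imply $H(c\mid u)\leq21\ell d\alpha+2\eta$.
On the other hand, given $u$, each color with a non-empty list has probability at most $e^{-22\ell d}$.
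Thus $H(c\mid u)\geq22\ell d\alpha$, and $\alpha\leq2\eta$.
\end{proof}

\subsection{The tower}\label{sec:def-tower}

Suppose that $X_{k-1}$ is built, and set $m_k=k|X_{k-1}|$.
We choose $N_k\geq2$ and an $N_k$-lift $X_k$ of $X_{k-1}$ such that
\begin{enumerate}
\item the lift is $m_k$-spectral,
\item the lift is $(2^{6m_k},2^{-k})$-typical, and
\item every non-trivial element of $\Gamma$ of length at most $k$ fixes at most $2^{-k}|X_k|$ points.
\end{enumerate}
A random lift has the first two properties with high probability, by Lemmas~\ref{lem:spectral} and~\ref{lem:typical}.
For the third one, follow a reduced word of length $j$ from a given point.
Until a point is repeated, each step exposes a new value of a permutation.
So a repetition has probability at most $j^2/(N_k-j)$, and we conclude by Markov's inequality.
Note that the sequence $m_k$ is increasing, and that the first two properties persist when $m_k$ is replaced by a smaller integer.

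From now on $(X,\mu)$ is the limit of this tower.
The action is essentially free by the third property.
It is ergodic because every $X_k$ is transitive.
Indeed, assume that $X_{k-1}$ is transitive and that $A$ is a proper non-empty invariant subset of $X_k$.
Then $A$ has the same density in all fibers, and its centered indicator function violates~\eqref{eq:spectral} with $m=1$ and $K_{s,u}=1$.

\section{The tower is not collapsible}\label{sec:tower}

This section proves the central result of the paper.

\begin{theorem}\label{thm:tower}
Let $\eps=1/1000$. For every $d\geq1$ and every sufficiently large $k_0$, the action $\Gamma\curvearrowright(X,\mu)$ has no $(m_{k_0},d,\eps)$-partition.
\end{theorem}

We fix $d$, and assume that $Y$ is an $(m,d,\eps)$-partition with $m=m_{k_0}$, witnessed by sets $W_s$ and $D_s$.
All the constants introduced below depend on $d$ only, and in particular not on $k_0$ or $Y$.
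We discard null sets without further notice.

\subsection{Revealing a point level by level}

For a measurable set $A\subseteq X$ and $z\in X_k$, let $p(A\mid z)$ be the conditional measure of $A$ given $x_{\leq k}=z$.
For $x\in A$, define a function on $[N_k]$ by
\[
\psi^A_k(x)(v)=\sqrt{\frac{p(A\mid x_{<k},v)}{p(A\mid x_{<k})}} .
\]
Its square is the density of the law of $x_k$ given $A$ and $x_{<k}$.
In particular it is a unit vector of $L^2([N_k])$.
The definition is equivariant:
\begin{equation}\label{eq:equiv}
\psi_k^{sA}(sx)=\pi_{s,x_{<k}}\,\psi_k^A(x).
\end{equation}
These vectors change little when $A$ is replaced by a sizable subset.

\begin{lemma}\label{lem:subset}
Let $B\subseteq A$ have positive measure, and let $\theta>0$. Then
\begin{enumerate}
\item $\displaystyle\int_B\sum_{k\geq1}\|\psi_k^B(x)-\psi_k^A(x)\|^2\,d\mu\leq\mu(B)\log\frac{\mu(A)}{\mu(B)}\leq\mu(A)$, and
\item the points $x\in B$ with $p(B\mid x_{\leq k})<\theta\,p(A\mid x_{\leq k})$ for some $k$ form a set of measure at most $\theta\mu(A)$.
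\end{enumerate}
\end{lemma}

\begin{proof}
Let $f_k(x)=p(B\mid x_{\leq k})/p(A\mid x_{\leq k})$, so that $f_k\leq1$ and $f_0=\mu(B)/\mu(A)$.
We apply~\eqref{eq:hell} to the laws of $x_k$ given $(B,x_{<k})$ and given $(A,x_{<k})$.
After integration we get
\[
\int_B\|\psi_k^B-\psi_k^A\|^2\,d\mu\leq\int_B(\log f_k-\log f_{k-1})\,d\mu .
\]
The sum telescopes, which gives the first item.
For the second one, consider the maximal cylinders $\{x_{\leq k}=z\}$ such that $p(B\mid z)<\theta p(A\mid z)$.
They are pairwise disjoint, and we sum over them.
\end{proof}

Let $A(x)$ be the part of $Y$ containing $x$.
We set
\[
\psi_k(x)=\psi_k^{A(x)}(x)\qquad\text{and}\qquad r_k(x)=-\log p\big(A(x)\mid x_{\leq k}\big),
\]
and we let $\xi_k(x)$ be the orthogonal projection of $\psi_k(x)$ on $\mathcal H_{N_k}$.
The vector $\xi_k(x)$ has norm at most $1$, and depends only on $x_{<k}$ and $Y(x)$.
Since $\mu(A(x))=1/(k_0|X_{k_0-1}|)$, and by martingale convergence,
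\begin{equation}\label{eq:ends}
r_{k_0-1}(x)\geq\log k_0\qquad\text{and}\qquad\lim_{k\to\infty}r_k(x)=0 .
\end{equation}
The lack of equivariance of the vectors $\xi_k$ is measured by
\[
\Delta_s(x)=\Big(\sum_{k\geq k_0}\big\|\xi_k(sx)-\pi_{s,x_{<k}}\xi_k(x)\big\|^2\Big)^{1/2}.
\]

\begin{lemma}\label{lem:edges}
For each $s\in S$ we have $\int_{D_s}\Delta_s^2\,d\mu\leq4d$.
Moreover there is a set $D'_s\subseteq D_s$ of measure at least $1-3\eps$ on which $|r_k(x)-r_k(sx)|\leq\log(d/\eps)$ for all $k$.
\end{lemma}

\begin{proof}
We partition $D_s$ into the sets $B=D_s\cap A\cap s^{-1}A'$, where $A$ and $A'$ are parts of $Y$.
Each part contains at most $d$ of the non-empty sets $B$, and at most $d$ of the non-empty sets $sB$.
For $x\in B$, equation~\eqref{eq:equiv} gives
\[
\big\|\xi_k(sx)-\pi_{s,x_{<k}}\xi_k(x)\big\|^2\leq2\big\|\psi_k^{A'}(sx)-\psi_k^{sB}(sx)\big\|^2+2\big\|\psi_k^B(x)-\psi_k^A(x)\big\|^2 .
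\]
We sum over $k$, integrate over $B$, and apply the first item of Lemma~\ref{lem:subset} to $B\subseteq A$ and to $sB\subseteq A'$.
Summing over $B$ gives the bound $2d+2d$.

Next we apply the second item to the same inclusions, with $\theta=\eps/d$.
This excludes a subset of $D_s$ of measure at most $2\eps$.
For every remaining $x\in B$ and every $k$, both $p(A\mid x_{\leq k})$ and $p(A'\mid(sx)_{\leq k})$ lie between $p(B\mid x_{\leq k})$ and $p(B\mid x_{\leq k})/\theta$.
\end{proof}

\subsection{Information cannot arrive gradually}

For $k_0-1\leq k\leq\infty$, let $Q_k(x)=\sum_{j=k_0}^k\|\xi_j(x)\|^2$.
We would like to apply Lemma~\ref{lem:poincare} to the vectors $\xi_k$, but nothing is known of them outside $D_s$.
We therefore truncate them first.

\begin{lemma}\label{lem:energy}
There is a constant $b$ such that $\mu(Q_\infty>b)\leq13\eps$.
\end{lemma}

\begin{proof}
Let $b>1$, and for $k\geq k_0$ set $\zeta_k(x)=\xi_k(x)\one[Q_k(x)\leq b]$.
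This still depends only on $x_{<k}$ and $Y(x)$.
We always have $\sum_k\|\zeta_k(x)\|^2\leq b$, and this sum is at least $b-1$ when $Q_\infty(x)>b$.
Set
\[
T_s(x)=\sum_{k\geq k_0}\big\|\zeta_k(sx)-\pi_{s,x_{<k}}\zeta_k(x)\big\|^2 .
\]
Clearly $T_s\leq4b$. We claim that also
\begin{equation}\label{eq:trunc}
T_s\leq\Delta_s^2+1+2\Delta_s\sqrt b .
\end{equation}
Let $\kappa(x)$ be the supremum of the indices $k$ with $Q_k(x)\leq b$.
If $\kappa(x)=\kappa(sx)$, then $T_s(x)\leq\Delta_s(x)^2$.
Otherwise, by symmetry, assume that $\kappa:=\kappa(x)<\kappa(sx)$.
The terms with $k\leq\kappa$ contribute at most $\Delta_s(x)^2$, and the others at most $b-Q_\kappa(sx)$.
Now $b-1\leq Q_\kappa(x)\leq b$, and $\sqrt{Q_\kappa(sx)}\geq\sqrt{Q_\kappa(x)}-\Delta_s(x)$ by the triangle inequality.
Hence $Q_\kappa(sx)\geq b-1-2\Delta_s(x)\sqrt b$, which proves~\eqref{eq:trunc}.

We use~\eqref{eq:trunc} on $D_s$ and the bound $4b$ elsewhere.
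By Lemma~\ref{lem:edges} and the Cauchy--Schwarz inequality,
\[
\int T_s\,d\mu\leq4d+1+4\sqrt{db}+4\eps b .
\]
Every lift of index $k\geq k_0$ is $m$-spectral. Summing Lemma~\ref{lem:poincare} over these levels gives
\[
(b-1)\,\mu(Q_\infty>b)\leq3\big(4d+1+4\sqrt{db}\big)+12\eps b .
\]
It remains to take $b$ large enough in terms of $d$.
\end{proof}

A bound on $Q_\infty$ does not bound the total decrease of $r_k$, since a single level can carry any amount of information.
It does bound the number of places where $r_k$ stops.
Let $R(x)$ be the number of integers $j$ such that $r_k(x)\in[j,j+1)$ for some $k\geq k_0-1$.

\begin{lemma}\label{lem:values}
There is a constant $R_0$ such that $\mu(R>R_0)\leq15\eps$.
\end{lemma}

\begin{proof}
Let $\mathcal G_k$ be the $\sigma$-algebra generated by $Y$ and $x_{\leq k}$.
Given $\mathcal G_{k-1}$, the function $\psi=\psi_k(x)$ is known, and $x_k$ has density $\psi^2$.
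The increment $g_k=r_{k-1}-r_k$ equals $\log\psi(x_k)^2$.
Set $\bar g_k=g_k\one[|g_k|\leq1]$.
We claim that, for an absolute constant $C$,
\begin{equation}\label{eq:moments}
\mathbb P\big(|g_k|>1\mid\mathcal G_{k-1}\big),\qquad\big|\mathbb E(\bar g_k\mid\mathcal G_{k-1})\big|,\qquad\mathbb E\big(\bar g_k^2\mid\mathcal G_{k-1}\big)\quad\text{are at most }C\|\xi_k\|^2 .
\end{equation}
Write $\langle\cdot\rangle$ for the average over $[N_k]$.
We have $\langle\psi^2\rangle=1$ and $\|\xi_k\|^2=1-\langle\psi\rangle^2$, hence
\[
\langle(\psi-1)^2\rangle=2(1-\langle\psi\rangle)\leq2\|\xi_k\|^2 .
\]
Let $J=[e^{-1/2},e^{1/2}]$.
The three conditional expectations in~\eqref{eq:moments} are $\langle F(\psi)\rangle$, where $F(t)$ is respectively
\[
t^2\,\one[t\notin J],\qquad t^2\log(t^2)\,\one[t\in J]-(t^2-1),\qquad t^2\log^2(t^2)\,\one[t\in J].
\]
Each of these functions vanishes to second order at $t=1$, and is $O(1+t^2)$ on $[0,\infty)$.
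So each is $O((t-1)^2)$, which proves~\eqref{eq:moments}.

Let $b$ be given by Lemma~\ref{lem:energy}, and set $w_k=\one[Q_k\leq b]$ for $k\geq k_0$.
It is $\mathcal G_{k-1}$-measurable, and $\sum_kw_k\|\xi_k\|^2\leq b$.
By~\eqref{eq:moments}, and by Doob's $L^2$ inequality for the martingale part of the second sum,
\[
\mathbb E\sum_{k\geq k_0}w_k\one[|g_k|>1]\leq Cb\qquad\text{and}\qquad\mathbb E\sup_K\Big|\sum_{k=k_0}^Kw_k\bar g_k\Big|\leq Cb+2\sqrt{Cb}.
\]
By Markov's inequality, there is a constant $b'$ bounding both random variables outside a set of measure $2\eps$.
Take $x$ outside this set with $Q_\infty(x)\leq b$, so that all the $w_k$ equal $1$.
The sequence $r_k(x)$ makes at most $b'$ steps of size more than $1$.
They cut it into at most $b'+1$ stretches, each staying in an interval of length $2b'$.
Therefore $R(x)\leq(b'+1)(2b'+2)$.
\end{proof}

\subsection{Information cannot arrive at once}

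We can now finish the proof by finding a long jump and applying Lemma~\ref{lem:lists}.

\begin{proof}[Proof of Theorem~\ref{thm:tower}]
\textbf{Choosing a window.}
Define windows $[a_j,a'_j]$ by
\[
a_1=1,\qquad a'_j=a_j+\log(d/\eps)+22d\lceil e^{a_j}\rceil,\qquad a_{j+1}=a'_j+2,
\]
and let $J=\lceil R_0/\eps\rceil$.
These numbers depend on $d$ only.
We may thus assume that $\log k_0>a'_J$ and $2^{2-k_0}<1/4$.

Say that $x$ \emph{visits} a window if the window contains $r_k(x)$ for some $k\geq k_0-1$.
A unit interval meets at most one window, so $x$ visits at most $R(x)$ windows.
By Lemma~\ref{lem:values}, one of the first $J$ windows, say $[a,a']$, is visited by a set of measure at most $15\eps+R_0/J\leq16\eps$.
Let $X'$ be the set of points that do not visit it.
For $x\in X'$, let $k(x)$ be the least $k\geq k_0$ with $r_k(x)<a$.
By~\eqref{eq:ends} it exists, and
\begin{equation}\label{eq:jump}
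p\big(A(x)\mid x_{\leq k(x)}\big)>e^{-a}\qquad\text{and}\qquad p\big(A(x)\mid x_{<k(x)}\big)<e^{-a'} .
\end{equation}

\textbf{Extracting a core.}
For each $s\in S$, put an edge labeled $s$ from $x$ to $sx$ whenever $x\in D'_s$ and $x,sx\in X'$.
The \emph{measure} of a set of edges is the sum over $s$ of the measure of the origins of its edges labeled $s$.
The set of all edges has measure at least $3(1-35\eps)$.
The two ends of an edge have the same value of $k(\cdot)$, by Lemma~\ref{lem:edges} and since $a'-a>\log(d/\eps)$.

We delete all the vertices that have edges in fewer than three directions, and we repeat this for countably many rounds.
Let $Z\subseteq X'$ be the set of remaining vertices.
As degrees are finite, each of them has edges to $Z$ in at least three directions.
A deleted vertex takes at most two edges with it.
Since the action preserves $\mu$, the deleted edges have measure at most $2$.
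The remaining edges have measure at most $3\mu(Z)$, so
\begin{equation}\label{eq:core}
\mu(Z)\geq\frac{3(1-35\eps)-2}{3}>\frac14 .
\end{equation}

\textbf{Forming the lists.}
Fix $k\geq k_0$. For $z\in X_k$, let
\[
\Lambda^k(z)=\{Y(x):\ x\in Z,\ k(x)=k,\ x_{\leq k}=z\}.
\]
We check the assumptions of Lemma~\ref{lem:lists} with $\ell=\lceil e^a\rceil$.
By the first inequality of~\eqref{eq:jump}, each list has at most $\ell$ elements.
Suppose that $y$ appears in a list over $u\in X_{k-1}$, and let $A=Y^{-1}(y)$.
Then $p(A\mid u)<e^{-a'}$, while $p(A\mid u,v)>e^{-a}$ whenever $y\in\Lambda^k(u,v)$.
Since $p(A\mid u)$ is the average of the numbers $p(A\mid u,v)$, the proportion of such indices $v$ is at most $e^{a-a'}\leq e^{-22\ell d}$.
Finally, let $x$ witness that $y\in\Lambda^k(z)$, and let $x$ have an edge to $Z$ in direction $t$.
Then $k(tx)=k$, so $Y(tx)\in\Lambda^k(tz)$, and $(y,Y(tx))\in W_t$.
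Hence $y$ is supported in at least three directions.

The $k$-th lift is $(2^{6m},2^{-k})$-typical, because $m\leq m_k$.
By Lemma~\ref{lem:lists}, the proportion of points of $X_k$ with a non-empty list is at most $2^{1-k}$.
Every $x\in Z$ lies over such a point for $k=k(x)$. Therefore
\[
\mu(Z)\leq\sum_{k\geq k_0}2^{1-k}=2^{2-k_0}<\frac14,
\]
which contradicts~\eqref{eq:core}.
\end{proof}

\section{Consequences and sharpness}\label{sec:consequences}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
The action $\Gamma\curvearrowright X$ of Section~\ref{sec:def-tower} is essentially free, ergodic and profinite.
By Theorem~\ref{thm:tower} it is not collapsible.
By Theorem~\ref{thm:collapsible} all its homomorphisms to Lipschitz relations are trivial.

We view $\Gamma$ as a subgroup of index two of $\F_2$, and take the induced action of $\F_2$ on two copies of $X$.
It is again essentially free, ergodic and profinite.
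Its orbit relation restricts to that of $\Gamma$ on the first copy, which meets every orbit.
A homomorphism to a Lipschitz relation is trivial on that copy, hence it is trivial.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:main}]
Here $X$ denotes the space of the $\F_2$-action. Its measure has no atom.

An orbit equivalence defined on a set $X_1$ of positive measure extends to a homomorphism on $X$.
Indeed, by ergodicity, we can first move almost every point into $X_1$, using the first suitable element in an enumeration of $\F_2$.
This homomorphism is injective on a set of positive measure, so it is not trivial.
As the orbit relation of a $C^1$ action is Lipschitz, the first item follows.

Ozawa and Popa~\cite{OP10} proved that, for an essentially free ergodic profinite action of $\F_2$, the factor $L^\infty(X)\rtimes\F_2$ has a unique Cartan subalgebra up to unitary conjugacy.
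An isomorphism with another group measure space factor can thus be made to match the two Cartan subalgebras, and it then yields an orbit equivalence~\cite{Sin55}.
This reduces the second item to the first.

The fundamental group of the surface of genus two maps onto $\F_2$.
The suspension of the resulting action is an inverse limit of finite covers of the surface.
Its fiber is $X$, and two points of the fiber are on the same leaf exactly when they are in the same orbit.
Assume that it embeds as in the third item.
Choose a countable foliation atlas, with a transversal in each chart.
Send $x\in X$ to the point where its plaque meets the transversal, in the first chart that contains it.
This is a homomorphism to a Lipschitz relation, and it sends distinct orbits to distinct classes.
Hence it is not trivial, a contradiction.
\end{proof}

We finally observe that both assumptions in the definition of a Lipschitz relation are needed.
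Consider the limit of any tower with all $N_k\geq2$.
Every group element preserves the first level at which two points differ.
So the action is isometric for a compatible metric, and finite dimension cannot be dropped.

For the regularity, let $b_k=\lceil\log_2N_k\rceil$, and choose integers $n_k$ with $n_{k+1}>n_k+b_k$ and $b_k/n_k\to0$.
Encode $x$ by a binary sequence, writing $x_k$ at the positions $n_k+1,\dots,n_k+b_k$ and zeros elsewhere.
Give binary sequences the doubling metric $2^{-i}$, where $i$ is the first position at which they differ.
If two points first differ at level $k$, then their distance, and that of their images under any group element, lie between $2^{-n_k-b_k}$ and $2^{-n_k}$.
The group therefore acts on a doubling Cantor set by maps that are H\"older of every exponent less than $1$.
The same holds for the induced action of $\F_2$.

\section{Conclusion}\label{sec:conclusion}

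We have built a profinite action of a free group with no smooth model, even up to orbit equivalence.
The only property of smooth actions that we used is the existence of balanced partitions of bounded degree at every size.
Several questions remain.

\medskip
\noindent\textbf{Explicit towers.}
Our lifts are random, and their degrees grow at a rate that we did not estimate.
Is there an arithmetic example?
Is the action of $\F_2$ on its profinite completion orbit equivalent to a smooth action?

\medskip
\noindent\textbf{Other groups.}
Does every residually finite non-amenable group have a profinite action that is not orbit equivalent to a smooth one?
Our construction relies on an abundance of finite covers, which is not available for groups with the congruence subgroup property.

\medskip
\noindent\textbf{Fractional partitions.}
Inequality~\eqref{eq:typical} concerns colorings of a random lift.
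An analogue for random colorings, with mutual information in place of entropy, would shorten Section~\ref{sec:tower} and should give a quantitative form of Theorem~\ref{thm:tower}.
We do not know whether it holds.

\medskip
\noindent\textbf{A converse.}
Does every ergodic collapsible action have a non-trivial homomorphism to a Lipschitz relation?
The partitions in the definition are not required to be nested, so a positive answer may need a stronger hypothesis.

\end{document}
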